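\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,booktabs}

\newtheorem*{introA}{Theorem~\ref{thm:ci}}
\newtheorem*{introB}{Theorem~\ref{thm:mild}}
\newtheorem*{introC}{Theorem~\ref{thm:sextic}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\def\KK{{\mathbb K}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\Cl{\operatorname{Cl}}
\def\Spec{\operatorname{Spec}}
\def\wt{\operatorname{wt}}
\def\ord{\operatorname{ord}}
\def\bangle#1{\langle #1 \rangle}

\begin{document}

\title[Rational factorial terminal Fano varieties]
{Rational Fano varieties of index one\\ with factorial terminal singularities}
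\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth sextic double solids and smooth hypersurfaces of degree $n+1$ in
$\PP^{n+1}$, where $n \ge 3$, are birationally superrigid and hence
irrational. We show that irrationality does not persist for the
singularities of the minimal model program. For every $n \ge 4$ we
construct rational hypersurfaces of degree $n+1$ in $\PP^{n+1}$ which
are factorial and terminal. More generally, we obtain such complete
intersections for every multidegree of index one, provided that the
dimension is at least four times the codimension. In high dimensions,
the hypersurfaces can be chosen with arbitrarily large discrepancies
over the singular locus. In dimension three, we present a rational
factorial sextic double solid with just two singular points, both
terminal.
\end{abstract}

\maketitle

\section*{Introduction}

Throughout, the ground field $\KK$ is algebraically closed and has
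characteristic zero. We are concerned with the rationality problem for
singular Fano varieties of index one. Iskovskikh and Manin~\cite{IM}
proved that a smooth quartic threefold is birationally superrigid, and
in particular irrational. The same holds for smooth sextic double
solids~\cite{Is}, for smooth quintic fourfolds~\cite{Pu}, for all smooth
hypersurfaces of degree $n+1$ in $\PP^{n+1}$ with $n \ge 3$,
see~\cite{dF1}, and for smooth complete intersections of index one,
codimension $c$ and dimension $n \ge 10c$, see~\cite{Zh}.

The natural setting for these theorems is that of $\QQ$-factorial
terminal Fano varieties of Picard number one, that is, of Mori fibre
spaces over a point. The question is whether at least irrationality
holds in this generality. Rigidity is known for factorial nodal quartic
threefolds~\cite{Me}, for factorial sextic double solids with
nodes~\cite{CP} or with $cA_1$-points~\cite{KOPP}, and in higher
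dimensions under various restrictions on the
singularities~\cite{EP,dF2,LZ}. It can fail for other terminal
singularities, as shown by Corti and Mella~\cite{CM} for quartics and by
Paemurru~\cite{Pa} for sextic double solids; see also the discussion of
finite pliability in~\cite{Ka}. A rational factorial sextic double solid
with canonical, non-isolated singularities occurs
in~\cite[Thms.~3.2 and~4.1, No.~9]{HHS}. To our knowledge, no rational
factorial terminal example was known among the sextic double solids, or
among the hypersurfaces of degree $n+1$ in $\PP^{n+1}$ with $n \ge 4$.

We answer the question in the negative for both classes. We call a
normal complete intersection $X$ in a possibly weighted projective space
{\em factorial\/} if $\mathcal{O}_X(1)$ is invertible and generates the
divisor class group $\Cl(X)$. The first result covers, in particular,
all the multidegrees treated in~\cite{Zh}.

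\begin{introA}
Let $d_1, \ldots, d_c \ge 2$ be integers with $d_1 + \ldots + d_c = n+c$
and $n \ge 4c$. Then there is a rational factorial complete intersection
$X \subseteq \PP^{n+c}$ of multidegree $(d_1,\ldots,d_c)$ with terminal
singularities. Its singular locus has dimension at most $3c-2$.
\end{introA}

Thus, for $n \ge 4$, a rational factorial terminal hypersurface of degree
$d$ in $\PP^{n+1}$ exists precisely when $d \le n+1$, see
Corollary~\ref{cor:degrees}. Each of our equations is a sum of two forms
that are homogeneous for a $\ZZ^c$-grading. This makes $X$ birational to
a torus quotient of $\PP^{n+c}$, and the work lies in choosing the
grading such that $X$ is terminal and factorial. A different grading
shows that no fixed lower bound on the discrepancies restores
irrationality in all dimensions.

\begin{introB}
Let $k \ge 2$ and $n \ge 2k(\log_2 k + 3)$ be integers. Then there is a
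rational factorial terminal hypersurface $X \subseteq \PP^{n+1}$ of
degree $n+1$ such that every prime divisor over $X$ with centre in the
singular locus has discrepancy at least $k$. The singular locus has
dimension less than $2k(\log_2 k + 2)$.
\end{introB}

In dimension three, terminal singularities are isolated, and we use
another construction. The following threefold is birational to a conic
bundle. Its factoriality comes from the fact that the generic conic has
no rational point.

\begin{introC}
In $\PP(1,1,1,1,3)$ with coordinates $x,u,s,v,w$, consider the sextic
double solid $X$ given by
$$
w^2 \ = \ \bigl(x(u-s)+v^2\bigr)^3 + xs^5 - v^2(u^4+u^3s+u^2s^2+us^3+s^4).
$$
Then $X$ is rational and factorial. It has precisely two singular points.
They are terminal, of types $cA_2$ and $cE_8$.
\end{introC}

Section~\ref{sec:constr} provides the multigraded construction and a
criterion for its discrepancies. The three theorems are proved in
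Sections~\ref{sec:ci}, \ref{sec:mild} and~\ref{sec:sextic}; the last of
these is independent of the others. Complete intersections in
$\PP^{n+c}$ with $n < 4c$ are not treated here.

\section{Complete intersections from multigradings}
\label{sec:constr}

It is classical that a hypersurface of a torus is rational if its Newton
polytope has lattice width one. We use a version of this for several
equations. For related uses of monomial equations in the construction of
rational terminal weighted hypersurfaces, see~\cite{Es}. Below,
{\em degree\/} always refers to the standard grading and {\em weight\/}
to the $\ZZ^c$-grading.

\begin{construction}
\label{constr:main}
Fix integers $c \ge 1$, $b \ge 4$, $m \ge c+1$ and
$d_1, \ldots, d_c \ge 2$ with
$$
N \ := \ d_1 + \ldots + d_c \ = \ bc+m-1,
$$
and a vector $q = (q_1,\ldots,q_b) \in \ZZ^b$ with $q_1 = 1$. Let
$e_1,\ldots,e_c$ be the standard basis of $\ZZ^c$. We grade the
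polynomial ring
$$
P \ := \ \KK[T_{ij},U_l; \ 1 \le i \le c, \ 1 \le j \le b, \ 1 \le l \le m]
$$
by $\wt(T_{ij}) := q_je_i$ and $\wt(U_l) := 0$. The variables
$T_{i1},\ldots,T_{ib}$ form the {\em $i$-th block}. Let $M_i$ be the set
of all monomials in $P$ of degree $d_i$ and weight $0$ or $e_i$, and let
$g_i$ be a general linear combination of the elements of $M_i$. Set
$n := N-c$ and
$$
R := P/\bangle{g_1,\ldots,g_c},
\qquad
X := \operatorname{Proj} R \subseteq \PP^N,
\qquad
\Lambda := V(U_1,\ldots,U_m) \subseteq \PP^N .
$$
\end{construction}

\begin{definition}
The data of~\ref{constr:main} are {\em reduced\/} if, for every $i$, the
set $M_i$ contains monomials involving only variables of the $i$-th
block, and the greatest common divisor of these monomials is squarefree.
\end{definition}

We use two standard criteria for unique factorization. By Grothendieck's
theorem~\cite[Exp.~XI, Cor.~3.14]{SGA2}, a local complete intersection
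ring which is factorial in codimension at most three is factorial. By
Nagata's criterion~\cite[\S 7]{Fo}, a noetherian domain is factorial if
its localization at a multiplicative set generated by prime elements is
factorial.

\begin{proposition}
\label{prop:basic}
For reduced data as in~\ref{constr:main}, the following statements hold.
\begin{enumerate}
\item
$X$ is a normal irreducible complete intersection of dimension $n$ with
$\omega_X \cong \mathcal{O}_X(-1)$, and $X \cap \Lambda$ has codimension
$m$ in $X$.
\item
The singular locus of $X$ lies in $\Lambda$ and has dimension at most
$(b-1)c-2$.
\item
$X$ is rational.
\item
If $m \ge 3$ holds, then $X$ is factorial.
\end{enumerate}
\end{proposition}

\begin{proof}
Each $M_i$ contains $U_1^{d_i}, \ldots, U_m^{d_i}$ and thus has no base
points outside $\Lambda$. By Bertini's theorem, the scheme
$X \setminus \Lambda$ is smooth of pure dimension $n$.

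Let $h_i$ be a general linear combination of those monomials of $M_i$
which involve only the $i$-th block. Then $V(h_i) \subseteq \KK^b$ is
smooth outside the coordinate hyperplanes and, since the data are
reduced, contains each of them with multiplicity at most one. Hence
$h_i$ is squarefree. Being a product of reduced hypersurfaces, the
scheme $V(h_1,\ldots,h_c) \subseteq \KK^{bc}$ is reduced of codimension
$c$. So, for the special choice $g_i = h_i$, the set $X \cap \Lambda$ has
dimension $(b-1)c-1$, and its subset where the Jacobian of
$(g_1,\ldots,g_c)$ has rank less than $c$ has dimension at most
$(b-1)c-2$. By semicontinuity of the fibre dimension, the same holds for
general $g_i$.

We have $n = (b-1)c+m-1$. Thus $X$ is a complete intersection of
dimension $n$, and its singular locus has codimension at least
$m+1 \ge 3$. By Serre's criterion $X$ is normal. Since it is connected,
it is irreducible. Together with the adjunction formula, this gives~(1)
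and~(2).

For~(3), consider the polynomial ring in $n+1$ variables
$$
S \ := \ \KK[T_{ij}T_{i1}^{-q_j}, \, U_l; \
1 \le i \le c, \ 2 \le j \le b, \ 1 \le l \le m].
$$
Inverting $T_{11},\ldots,T_{c1}$ in $P$ yields
$S[T_{11}^{\pm 1},\ldots,T_{c1}^{\pm 1}]$, and $S$ is the part of weight
zero of this ring. Consequently, we can write
$$
g_i \ = \ \alpha_i + \beta_i T_{i1},
\qquad
\alpha_i,\beta_i \in S.
$$
Here $\alpha_i$ and $\beta_i$ are nonzero, because $M_i$ contains
$U_1^{d_i}$ and $T_{i1}U_1^{d_i-1}$. Solving for the $T_{i1}$, we obtain
a degree preserving isomorphism
\begin{equation}
\label{eq:loc}
R[T_{i1}^{-1},\beta_i^{-1}; \ 1 \le i \le c]
\ \cong \
S[\alpha_i^{-1},\beta_i^{-1}; \ 1 \le i \le c].
\end{equation}
Hence $\KK(X)$ is generated by the $n$ fractions $Z/U_1^{\deg Z}$, where
$Z$ runs through the variables of $S$ different from $U_1$.

If $m \ge 3$ holds, then the singular locus of $\Spec R$ has codimension
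at least four; for the vertex, note that $n \ge bc \ge 4$. By
Grothendieck's theorem, the local ring of the vertex is factorial. As $R$
is normal and positively graded, $R$ is then factorial as well,
see~\cite[\S 10]{Fo}. So every prime divisor of $X$ is cut out by a form,
which proves~(4).
\end{proof}

We turn to the discrepancies. For a vector $t = (t_{ij}) \in \ZZ^{bc}$
and a Laurent monomial $\mu = \prod T_{ij}^{m_{ij}}$, we write
$t(\mu) := \sum m_{ij}t_{ij}$. The product of all the $T_{ij}$ is denoted
by $\tau$.

\begin{definition}
A monomial in the variables $T_{ij}$ is {\em distributable\/} if it is a
product $\mu_1 \cdots \mu_c$ of monomials such that each $\mu_i$ has
degree at most $d_i$ and weight $0$ or $e_i$.
\end{definition}

The proof of the following criterion is the usual computation with
Newton polyhedra, compare~\cite{Kh} and~\cite[\S 4]{Re}.

\begin{proposition}
\label{prop:discr}
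Consider reduced data as in~\ref{constr:main} and an integer $k \ge 1$.
Suppose that for every $t \in \ZZ^{bc}$ with
$\lambda := -\min t_{ij} \ge 1$ there is a distributable monomial $\mu$
such that
\begin{equation}
\label{eq:crit}
\lambda + t(\tau) - t(\mu) \ \ge \ k+1.
\end{equation}
Then every prime divisor over $X$ with centre in $X \cap \Lambda$ has
discrepancy at least $k$. In particular, $X$ is terminal.
\end{proposition}

\begin{proof}
The ideal sheaf of $\Lambda$ and the ideal sheaves generated by the sets
$M_i$ are monomial, and they are trivial outside $\Lambda$. Choose a
projective birational toric morphism $\pi \colon Y \to \PP^N$ with $Y$
smooth which makes all of them invertible and is an isomorphism over
$\PP^N \setminus \Lambda$. Then $\pi^{-1}(\Lambda)$ is the union of the
exceptional prime divisors $E$ of $\pi$.

Each $E$ is given by a primitive vector
$\omega_E \in \ZZ^{N+1}_{\ge 0}$ which assigns an order to every
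variable. It has at least one entry zero, and $\omega_E(U_l) \ge 1$
holds for all $l$. Write $|\omega_E|$ for the sum of the entries and
$\omega_E(M_i)$ for the minimal order of a monomial in $M_i$. Then
$$
K_Y \ = \ \pi^*K_{\PP^N} + \sum_E (|\omega_E|-1)E,
\qquad
\pi^*V(g_i) \ = \ D_i + \sum_E \omega_E(M_i)E,
$$
where $D_i$ is a general member of a base point free linear system. By
Bertini's theorem, $\widetilde{X} := D_1 \cap \ldots \cap D_c$ is smooth
and meets every $E$ transversally. So $\widetilde{X} \to X$ is a
resolution. The divisors $E|_{\widetilde{X}}$ are exceptional over $X$,
because $X \cap \Lambda$ has codimension $m \ge 2$. Adjunction gives
$$
K_{\widetilde{X}} \ = \ \pi^*K_X + \sum_E \delta_E \, E|_{\widetilde{X}},
\qquad
\delta_E \ := \ |\omega_E| - 1 - \sum_{i=1}^c \omega_E(M_i).
$$

We claim $\delta_E \ge k$. Set $\lambda := \min_l \omega_E(U_l)$ and
$t_{ij} := \omega_E(T_{ij}) - \lambda$. Since $\omega_E$ has an entry
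zero, we have $-\min t_{ij} = \lambda \ge 1$. Take
$\mu = \mu_1 \cdots \mu_c$ as in~\eqref{eq:crit} and a variable $U_l$ of
order $\lambda$. Then $\mu_iU_l^{d_i - \deg \mu_i}$ belongs to $M_i$, and
we obtain
$$
\omega_E(M_i) \ \le \ d_i\lambda + t(\mu_i),
\qquad
|\omega_E| \ \ge \ (N+1)\lambda + t(\tau).
$$
Because of $d_1 + \ldots + d_c = N$, this yields
$\delta_E \ge \lambda - 1 + t(\tau) - t(\mu) \ge k$.

Now let $F$ be a prime divisor over $X$ with centre in $\Lambda$. Its
centre on $\widetilde{X}$ lies in some $E$. Since $\widetilde{X}$ is
smooth, the discrepancy of $F$ over $X$ is at least
$\sum \delta_E \ord_F(E|_{\widetilde{X}}) \ge k$. Any other exceptional
divisor has positive discrepancy, as $X \setminus \Lambda$ is smooth.
\end{proof}

\section{Rational complete intersections of index one}
\label{sec:ci}

Here we apply the construction with blocks of four variables.

\begin{theorem}
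\label{thm:ci}
Let $d_1, \ldots, d_c \ge 2$ be integers with $d_1 + \ldots + d_c = n+c$
and $n \ge 4c$. Then there is a rational factorial complete intersection
$X \subseteq \PP^{n+c}$ of multidegree $(d_1,\ldots,d_c)$ with terminal
singularities. Its singular locus has dimension at most $3c-2$.
\end{theorem}

\begin{corollary}
\label{cor:degrees}
Let $n \ge 4$. There is a rational factorial terminal hypersurface of
degree $d$ in $\PP^{n+1}$ if and only if $d \le n+1$ holds.
\end{corollary}

\begin{proof}
For $d \ge n+2$, a resolution of a terminal hypersurface has positive
geometric genus. The case $d = n+1$ is Theorem~\ref{thm:ci}, and the case
$d \le 2$ is clear. For $3 \le d \le n$, take a general hypersurface with
a given point of multiplicity $d-1$. It is rational by projection and
smooth away from this point. Blowing up the point resolves it, with
discrepancy $n-d+1 > 0$. Factoriality follows from Grothendieck's
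theorem.
\end{proof}

For the rest of the section, let $d_1,\ldots,d_c$ be as in the theorem.
In Construction~\ref{constr:main} we take
$$
b \ := \ 4, \qquad q \ := \ (1,-1,-1,2), \qquad m \ := \ n+1-3c.
$$
The assumption $n \ge 4c$ gives $m \ge c+1$ and
$d_1 + \ldots + d_c \ge 5c$. We write $v_i,y_i,y_i',x_i$ for the
variables of the $i$-th block and $\tau_i$ for their product, and we drop
the index when only one block is involved. Thus $yv$ and $y^2x$ have
weight zero, whereas $v$ and $yx$ have weight $e_i$. The relevant
monomials are
\begin{equation}
\label{eq:list}
1, \qquad yx, \qquad v(yv), \qquad (yx)(yv), \qquad
v(yv)^2, \qquad (yx)(y^2x).
\end{equation}

\begin{lemma}
\label{lem:block}
Let $t$ assign integers to $v,y,y',x$ such that the smallest of them is
$-1$ and $t(y) \le t(y')$ holds. Then one of the monomials $\mu$
in~\eqref{eq:list} satisfies $t(\mu) < t(vyy'x)$.
\end{lemma}

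\begin{proof}
Let $r,p,p',s$ be the values of $t$ on $v,y,y',x$, and suppose that
$t(\mu) \ge r+p+p'+s$ holds for all six monomials. From $(yx)(yv)$ we get
$p \ge p'$, hence $p = p'$. The monomials $v(yv)$ and $(yx)(y^2x)$ then
give $r \ge p+s$ and $p+s \ge r$, so $s = r-p$. Next, $yx$ gives
$p+r \le 0$, and $v(yv)^2$ gives $2r \ge s$, that is, $p+r \ge 0$.
Therefore
$$
(r,p,p',s) \ = \ r \cdot (1,-1,-1,2).
$$
Finally, the monomial $1$ gives $r \le 0$. So the smallest value of $t$
is the even number $2r$, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:pack}
Fix $1 \le h \le c$. Let $\mu$ be either $\tau_h$ or one of the
monomials~\eqref{eq:list} in the variables of the $h$-th block. Then
$\mu \prod_{i \ne h} \tau_i$ is distributable.
\end{lemma}

\begin{proof}
Factor each $\tau_i$ as $(y_ix_i)(y_i'v_i)$, and factor the
monomials~\eqref{eq:list} as displayed. For every $i$, at most one of the
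resulting factors has weight $e_i$. Its degree is at most $2 \le d_i$,
and we put it into $\mu_i$. The other factors have weight zero and may go
into any $\mu_i$, subject to $\deg \mu_i \le d_i$.

Let $f_i \ge 0$ be the degree still available in $\mu_i$ and set
$f := f_1 + \ldots + f_c$. At this stage we have $f \ge 3c$. Observe that
$r$ quadratic factors can be placed whenever $f \ge 2r+c-1$ holds,
because then
$$
\sum_{i=1}^c \left\lfloor \frac{f_i}{2} \right\rfloor
\ \ge \ \frac{f-c}{2} \ \ge \ r - \frac{1}{2}.
$$
If $\mu$ is $\tau_h$ or one of the first four monomials
of~\eqref{eq:list}, then at most $c$ quadratic factors remain, and the
observation applies. For $\mu = v(yv)^2$, there remain $c+1$ quadratic
factors. As $v$ is linear, we have $f \ge 3c+1$, which suffices. For
$\mu = (yx)(y^2x)$, we first put $y^2x$ into some $\mu_i$ with
$f_i \ge 3$. Afterwards $f \ge 3c-3$ holds, which suffices for the
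remaining $c-1$ quadratic factors.
\end{proof}

Proposition~\ref{prop:basic} gives factoriality unless $m = 2$, which
happens only for the quintic fourfold. In this case we argue directly.

\begin{lemma}
\label{lem:quintic}
The data chosen above are reduced. For $c=1$ and $n=4$, the ring $R$ is
factorial.
\end{lemma}

\begin{proof}
The set $M_i$ contains a monomial of the form $(yv)^r$ or $v(yv)^r$, and
also the same monomial with $y'$ in place of $y$. Moreover, it contains
one of the form $(y^2x)^r$, $v(y^2x)^r$ or $(yx)(y^2x)^r$. The greatest
common divisor of these three monomials divides $v$. So the data are
reduced.

Now let $c=1$ and $n=4$, and write $g = \alpha + \beta v$ as in the proof
of Proposition~\ref{prop:basic}. By~\eqref{eq:loc}, the ring
$R[v^{-1},\beta^{-1}]$ is factorial. By Nagata's criterion, it suffices to
show that $v$ is prime in $R$ and that $\beta$ is prime in $R[v^{-1}]$.

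The form $g|_{v=0}$ is a general member of a linear system containing
$U_1^5$, $U_2^5$ and $yxU_1^3$. This system has no fixed component and is
not composed with a pencil. So $g|_{v=0}$ is irreducible by Bertini's
theorem, and $v$ is prime.

Next, $S = \KK[U_1,U_2,a,a',\xi]$ holds with $a := yv$, $a' := y'v$ and
$\xi := x/v^2$, and we have
$$
R[v^{-1}]/\bangle{\beta} \ \cong \ (S/\bangle{\alpha,\beta})[v^{\pm 1}].
$$
The polynomials $\alpha$ and $\beta$ are independent general members of
two monomial linear systems. These contain, respectively,
$$
U_1^5, \ U_2^5, \ aU_1^3, \ a'U_1^3, \ a^2\xi U_1^2
\qquad \text{and} \qquad
U_1^4, \ U_2^4, \ aU_1^2, \ a'U_1^2, \ a\xi U_1^3, \ a^2.
$$
Both systems are base point free on
$\Omega := \KK^5 \setminus V(U_1,U_2)$. On the torus $(\KK^*)^5$, each of
them defines a map to a projective space with fibres of dimension at most
one. Applying Bertini's theorem~\cite[Thm.~6.3]{Jo} twice, we see that
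the scheme $V(\alpha,\beta) \cap \Omega$ is smooth and irreducible of
dimension three. Since $a^2$ occurs in $\beta$, the part of
$V(\alpha,\beta)$ outside $\Omega$ has dimension at most two. Hence
$V(\alpha,\beta)$ is an irreducible, generically reduced complete
intersection, and thus integral. This shows that $\beta$ is prime.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ci}]
By Lemma~\ref{lem:quintic} and Proposition~\ref{prop:basic}, the variety
$X$ is a rational factorial complete intersection, and its singular locus
has dimension at most $3c-2$. It remains to verify~\eqref{eq:crit} with
$k=1$.

If $\lambda \ge 2$ holds, we take $\mu = \tau$, which is distributable by
Lemma~\ref{lem:pack}. If $\lambda = 1$ holds, choose a block, say the
$h$-th, on which $t$ attains the value $-1$. By symmetry, we may assume
$t(y_h) \le t(y_h')$. Lemma~\ref{lem:block} provides a monomial $\mu'$
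from~\eqref{eq:list} with $t(\mu') \le t(\tau_h)-1$. Then
$\mu := \mu' \prod_{i \ne h} \tau_i$ is distributable by
Lemma~\ref{lem:pack} and satisfies $\lambda + t(\tau) - t(\mu) \ge 2$.
\end{proof}

\begin{example}
For $c=1$ and $n=4$, we obtain a rational factorial terminal quintic in
$\PP^5$ as a general linear combination of the following monomials. Here
$y^j$ stands for any monomial of degree $j$ in $y,y'$, and $U^j$ for any
monomial of degree $j$ in $U_1,U_2$.
\begin{center}
\begin{tabular}{cl}
\toprule
Weight & Monomials \\
\midrule
$0$ & $U^5, \quad yvU^3, \quad y^2xU^2, \quad y^2v^2U, \quad y^3vx$ \\
\midrule
$1$ & $vU^4, \quad yxU^3, \quad yv^2U^2, \quad y^2vxU, \quad y^2v^3, \quad y^3x^2$ \\
\bottomrule
\end{tabular}
\end{center}
\end{example}

\section{Hypersurfaces with large discrepancies}
\label{sec:mild}

We now take a single block in which every weight is repeated many times.
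The resulting bound for the discrepancies is of order $n/\log n$. For
comparison, the blow-up of a smooth point has discrepancy $n-1$.

\begin{theorem}
\label{thm:mild}
Let $k \ge 2$ and $n \ge 2k(\log_2 k + 3)$ be integers. Then there is a
rational factorial terminal hypersurface $X \subseteq \PP^{n+1}$ of
degree $n+1$ such that every prime divisor over $X$ with centre in the
singular locus has discrepancy at least $k$. The singular locus has
dimension less than $2k(\log_2 k + 2)$.
\end{theorem}

\begin{proof}
Set $\ell := \lfloor \log_2 k \rfloor + 1$, so that $2^\ell \ge k+1$, and
let
$$
W \ := \ \{\pm 1, \pm 2, \pm 4, \ldots, \pm 2^\ell\}.
$$
In Construction~\ref{constr:main}, take $c := 1$, $d_1 := n+1$ and a
vector $q$ with $q_1=1$ which lists every element of $W$ exactly $k$
times. Then $b = 2k(\ell+1)$ holds, and the assumption on $n$ gives
$$
d_1 \ \ge \ b+2k, \qquad m \ = \ n+2-b \ \ge \ 3.
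$$
If $Z$ and $Z'$ are variables of weights $1$ and $-1$, then $M_1$ contains
a monomial $(ZZ')^r$ or $Z(ZZ')^r$. Because of $k \ge 2$, there are two
disjoint such pairs of variables, and hence the data are reduced. By
Proposition~\ref{prop:basic}, the hypersurface $X$ is rational and
factorial, and its singular locus lies in $\Lambda$ and has dimension at
most $b-3$.

We verify~\eqref{eq:crit}. Let $t \in \ZZ^b$ be given, with minimal entry
$-\lambda \le -1$. For each $w \in W$, choose among the variables of
weight $w$ a variable $Z_w$ on which $t$ is minimal. The monomial
$$
\tau' \ := \ \prod_{w \in W} Z_w^k
$$
has weight zero and degree $b$, and it satisfies $t(\tau') \le t(\tau)$.
Consider the following Laurent monomials of weight zero:
$$
Z_wZ_{-w} \quad \text{for } w = 1,2,4,\ldots,2^\ell,
\qquad
Z_{2w}Z_{-w}Z_w^{-1} \quad \text{for } w = 1,2,4,\ldots,2^{\ell-1}.
$$
If $\varrho$ is one of them, then $\tau'\varrho^k$ and $\tau'\varrho^{-k}$
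are monomials of weight zero and degree at most $b+2k$. So both are
distributable.

Suppose that $t(\varrho) \ne 0$ holds for some $\varrho$. Then one of the
monomials $\mu = \tau'\varrho^{\pm k}$ satisfies
$t(\mu) \le t(\tau) - k$, and~\eqref{eq:crit} follows from
$\lambda \ge 1$. Otherwise, we have $t(Z_w) = w \, t(Z_1)$ for all
$w \in W$. The minimum of $t$ is attained on one of the $Z_w$, and thus
$\lambda = 2^\ell |t(Z_1)|$. As $\lambda$ is positive, this gives
$\lambda \ge k+1$, and~\eqref{eq:crit} holds with $\mu = \tau'$.
Proposition~\ref{prop:discr} completes the proof.
\end{proof}

\section{Geometry of a rational sextic double solid}
\label{sec:sextic}

A threefold singularity is {\em compound Du Val\/} if it has a hyperplane
section with a Du Val singularity; its type is that of the general such
section. By a theorem of Reid, the Gorenstein terminal threefold
singularities are precisely the isolated compound Du Val points,
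see~\cite{Re} and~\cite[Cor.~5.38]{KM}.

\begin{theorem}
\label{thm:sextic}
In $\PP(1,1,1,1,3)$ with coordinates $x,u,s,v,w$, consider the sextic
double solid $X$ given by
$$
w^2 \ = \ \bigl(x(u-s)+v^2\bigr)^3 + xs^5 - v^2(u^4+u^3s+u^2s^2+us^3+s^4).
$$
Then $X$ is rational and factorial. It has precisely two singular points.
They are terminal, of types $cA_2$ and $cE_8$.
\end{theorem}

Note that $X$ avoids the singular point of the ambient space. We denote
the right hand side of the equation by $f$ and set
$$
y \ := \ u-s, \qquad z \ := \ xy+v^2, \qquad
Q(u,s) \ := \ \frac{u^5-s^5}{u-s}.
$$
Then $f = z^3 + xs^5 - v^2Q$ holds. Using $yQ = u^5-s^5$, we obtain
\begin{equation}
\label{eq:ident}
f \ = \ z^3 + xu^5 - zQ,
\qquad\qquad
yf \ = \ yz^3 + zs^5 - u^5v^2.
\end{equation}
On the chart $y=1$, we can replace the coordinate $x$ with $z = x+v^2$.
By the second identity, $X \setminus V(y)$ is the spectrum of
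\begin{equation}
\label{eq:chart}
A \ := \ \KK[z,s,v,w] \, / \, \bangle{w^2 + u^5v^2 - z(z^2+s^5)},
\qquad \text{where } u = s+1.
\end{equation}

\begin{lemma}
\label{lem:sing}
The singular points of $X$ are $p_1 = [0,1,0,0,0]$ and
$p_2 = [1,0,0,0,0]$. They are compound Du Val points of types $cA_2$ and
$cE_8$, respectively.
\end{lemma}

\begin{proof}
A singular point in the chart~\eqref{eq:chart} satisfies
$$
w = 0, \qquad u^5v = 0, \qquad 3z^2+s^5 = 0, \qquad u^4v^2 = zs^4.
$$
The second and fourth equations give $zs = 0$, and then the third gives
$z = s = 0$. So $u = 1$ and $v = 0$ hold, and we arrive at $p_1$. The
local equation there is $w^2+v^2-z^3+5sv^2$ plus terms of order at least
four. The section $s=0$ is the $A_2$-singularity $w^2+v^2 = z^3$. Since
the quadratic part has rank two, the general section is of type $A_2$ as
well.

At a singular point with $y = 0$, we have $w = f = 0$, and the derivative
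$\partial f/\partial x = 3yz^2+s^5$ vanishes. This gives $s = u = 0$. Then
$f = v^6$ forces $v = 0$, and we arrive at $p_2$. On the chart $x=1$, the
functions $z,u,v,w$ are coordinates, with $s = u-z+v^2$. By the first
identity of~\eqref{eq:ident}, the equation of $X$ reads
$$
w^2 \ = \ z^3 + u^5 - z\,Q(u,u-z+v^2).
$$
A general hyperplane through $p_2$ expresses $v$ as a linear form in
$w,z,u$. Give these three variables the weights $15,10,6$. Then
$w^2-z^3-u^5$ is homogeneous of weight $30$, and every term of $zQ$ has
weight at least $34$. So the section is an $E_8$-singularity.
\end{proof}

\begin{lemma}
\label{lem:ufd}
The ring $A$ of~\eqref{eq:chart} is factorial.
\end{lemma}

\begin{proof}
Set $B := \KK[z,s]$ and $h := z(z^2+s^5)$. We first show that every
irreducible $p \in B$ stays prime in $A$. Let $\kappa$ be the field of
fractions of $B/\bangle{p}$. Since $A/\bangle{p}$ is free over
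$B/\bangle{p}$, it embeds into
$$
\kappa[v,w] \, / \, \bangle{w^2 - (h-u^5v^2)}.
$$
So it suffices to see that $h - u^5v^2$ is not a square in $\kappa[v]$. If
$h$ and $u$ are both nonzero in $\kappa$, this is clear, as the polynomial
then has two distinct roots. Three cases remain.
\begin{enumerate}
\item
For $p = u$, we have $\kappa = \KK(z)$, and $h = z(z^2-1)$ is not a
square.
\item
For $p = z$, we have $\kappa = \KK(s)$ and $h=0$, and $-u = -s-1$ is not
a square.
\item
For $p = z^2+s^5$, we have $\kappa = \KK(\theta)$ with $\theta = z/s^2$
and $s = -\theta^2$. Again $h=0$ holds, and $-u = \theta^2-1$ is not a
square.
\end{enumerate}

By Nagata's criterion, it remains to show that $A \otimes_B L$ is
factorial, where $L := \KK(z,s)$. Its spectrum is the complement of the
divisor $D = V(r)$ of degree two in the smooth conic
$$
C \ := \ V(w^2 + u^5v^2 - hr^2) \ \subseteq \ \PP^2_L .
$$
Consider the $z$-adic valuation of $L$. By~(2), the element $-u^5$ is not
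a square in its residue field. Hence, for any $(w,v) \in L^2$ different
from $(0,0)$, the element $w^2+u^5v^2$ is nonzero and has even order. As
$h$ has order one, $C$ has no $L$-rational point. By the Riemann--Roch
theorem, every divisor on $C$ therefore has even degree, and the divisors
of degree zero are principal. Thus $D$ generates $\Cl(C)$, and
$\Cl(C \setminus D)$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sextic}]
By Lemma~\ref{lem:sing}, the threefold $X$ is normal and has two singular
points, which are terminal by Reid's theorem. The Cartier divisor
$X \cap V(y)$ is given by
$$
w^2 \ = \ v^6 + xs^5 - 5v^2s^4.
$$
The right hand side has degree one in $x$ and thus is not a square. So
this divisor is prime. By Lemma~\ref{lem:ufd}, its complement has trivial
class group. Hence $\mathcal{O}_X(1)$ generates $\Cl(X)$, which means that
$X$ is factorial.

To see that $X$ is rational, we work in the chart~\eqref{eq:chart} and set
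$$
\zeta \ := \ \frac{z}{s^2}, \qquad
\nu \ := \ \frac{u^2v}{s^3}, \qquad
\eta \ := \ \frac{w}{s^3}.
$$
Then $\KK(X)$ is generated by $s,\zeta,\nu,\eta$, and the functions
$s,\zeta,\nu$ are algebraically independent. Dividing the equation
of~\eqref{eq:chart} by $s^6$ gives
$$
\eta^2 + (s+1)\nu^2 \ = \ \zeta^3 + s\zeta,
\qquad \text{hence} \qquad
s \ = \ \frac{\eta^2+\nu^2-\zeta^3}{\zeta-\nu^2}.
$$
We conclude $\KK(X) = \KK(\zeta,\nu,\eta)$.
\end{proof}

\end{document}
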